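# Kurzweil's Theorem for the squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational $\alpha$ and every non-increasing $\psi$, we determine the measure of the set of $y$ such that $\|n^2\alpha-y\|<\psi(n)$ infinitely often. It is $0$ or $1$ according to the behavior of an explicit series. We deduce an exact description of the $\alpha$ for which divergence of $\sum\psi(n)$ always gives full measure. We also show that $1/(n\log n)$ is the best rate valid for all quadratic polynomials with irrational leading coefficient.

## 1. Informal introduction

Place the points $\alpha,2\alpha,3\alpha,\dots$ on the circle $\mathbb T=\mathbb R/\mathbb Z$, and surround the $n$th one by an arc of radius $\psi(n)$, where $\psi$ is non-increasing. If $\sum\psi(n)$ converges, then almost no point lies in infinitely many arcs. Solving a problem of Steinhaus, Kurzweil [14] showed that the badly approximable $\alpha$ are precisely those for which divergence always gives full measure. Sixty years later, Fuchs and Kim [4] found a series that decides the matter for each pair $(\alpha,\psi)$. See [12] for matrices and for further references.

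We solve the same two problems for the points $\alpha,4\alpha,9\alpha,\dots$.

For typical $\alpha$ the answer is known. Using the pair correlation theorem of Rudnick and Sarnak [15], Boshernitzan and Chaika [2] showed that for almost every $\alpha$, divergence always gives full measure. They also noted that this fails on a residual set. Their argument applies whenever the pair correlation is Poissonian, so by a recent theorem of Hille [8] it covers every irrational $\alpha$ of irrationality exponent less than $3$. Heath-Brown [7] had earlier bounded the pair correlation under a stronger Diophantine condition. Results for other integer sequences and almost every $\alpha$ are in [6, 13]. To our knowledge, no characterization like Kurzweil's and no criterion valid for all $\alpha$ was known for the squares.

The difficulty comes from very good rational approximations. When $\alpha$ is close to $a/q$, the points $n^2\alpha$ gather in clusters, one for each square modulo $q$. Unlike in the linear case, different clusters fill up at different speeds, and these speeds depend on the factorization of $q$. We show that this clustering is the only obstruction to full measure, and we compute its effect up to a constant factor.

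## 2. Statement of results

Throughout, $\alpha$ is irrational, $\psi:\mathbb N\to\mathbb R_{>0}$ is non-increasing, and $\|\cdot\|$ is distance to $\mathbb Z$. The linear criterion can be written as follows.

**Fuchs–Kim Theorem** ([4]). *The set of $y\in\mathbb T$ such that $\|n\alpha-y\|<\psi(n)$ infinitely often has measure $0$ or $1$ according as*
$$\sum_n\min\Big\{\psi(n),\ \min_{1\le m\le n}\|m\alpha\|\Big\}$$
*converges or diverges.*

Let
$$W(\alpha,\psi)\overset{\rm def}{=}\{y\in\mathbb T:\|n^2\alpha-y\|<\psi(n)\text{ for infinitely many }n\},$$
and let $\mathbf K$ be the set of $\alpha$ such that $W(\alpha,\psi)$ has full measure whenever $\sum\psi(n)=\infty$.

**Question.** What is the measure of $W(\alpha,\psi)$? Which numbers belong to $\mathbf K$?

We give the criterion in two forms. The first is
$$S(\alpha,\psi)\overset{\rm def}{=}\sum_{n\ge2}\min\{\psi(n),\gamma_n\},\qquad \gamma_n\overset{\rm def}{=}\min_{1\le m<n}\|(n^2-m^2)\alpha\|.$$

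The second is computed from the continued fraction of $\alpha$. Put
$$\ell_q(n)\overset{\rm def}{=}\frac{q}{\#\{m\bmod q: m^2\equiv n^2\ (\mathrm{mod}\ q)\}}.$$
The letters $M,N$ always denote elements of $\{2,4,8,\dots\}$. Given $N$, let $a/q$ be the last convergent of $\alpha$ with $q\le N^{3/2}$, and let $\delta=|\alpha-a/q|$. We say that $N$ *belongs to* $q$. Define
$$\psi_N(n)\overset{\rm def}{=}\begin{cases}\psi(N)&\text{if }N\le\ell_q(n),\\ \min\{\psi(N),\,N\delta\,\ell_q(n)\}&\text{if }N>\ell_q(n),\end{cases}$$
and
$$\Sigma(\alpha,\psi)\overset{\rm def}{=}\sum_N\frac Nq\sum_{n=1}^q\psi_N(n).$$

**Theorem 2.1.** *The series $S(\alpha,\psi)$ and $\Sigma(\alpha,\psi)$ converge or diverge together. The set $W(\alpha,\psi)$ has measure $0$ if they converge, and measure $1$ if they diverge.*

For a convergent $a/q$ of $\alpha$, let
$$\Lambda(a/q)\overset{\rm def}{=}\frac1q\sum_{n=1}^q\min\Big\{1,\ \ell_q(n)\,\Big|\alpha-\frac aq\Big|^{1/3}\Big\}.$$

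**Theorem 2.2.** *We have $\alpha\in\mathbf K$ if and only if $\inf\Lambda(a/q)>0$, the infimum being taken over the convergents of $\alpha$.*

**Remark.** The obvious analogue of bad approximability is
$$\inf q^3|\alpha-a/q|>0.\tag{1}$$
Since $\ell_q(n)\le q$, this is necessary for membership in $\mathbf K$. We show in §4 that it is not sufficient.

In §5 we find the best rate that holds for all quadratic polynomials with irrational leading coefficient (Theorem 5.1), and deduce a dimension formula (Corollary 5.2).

We write $\tau,\omega,\varphi$ for the usual arithmetic functions, $\mathrm e(x)=\exp(2\pi ix)$, and $B(x,\rho)$ for the open arc with center $x$ and radius $\rho$. If $q^+$ is the convergent denominator following $q$, then
$$\frac1{2qq^+}<\delta<\frac1{qq^+}.\tag{2}$$

## 3. Proof of Theorem 2.1

We prove three implications: if $\Sigma$ converges then so does $S$; if $S$ converges then $W$ is null; and if $\Sigma$ diverges then $W$ is full. The second is the easiest.

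**Lemma 3.1.** *If $S(\alpha,\psi)<\infty$, then $W(\alpha,\psi)$ is null.*

**Proof.** For $\eta>0$, let $U_\eta=\bigcup_nB(n^2\alpha,\min\{\psi(n),\eta\})$. The radii are non-increasing, so the $n$th arc adds measure at most $\min\{2\psi(n),2\eta,\gamma_n\}$ to the earlier ones. By dominated convergence, $\operatorname{Leb}(U_\eta)\to0$ as $\eta\to0$. Since $(n^2\alpha)$ is dense, this forces $\psi(n)\to0$. Hence $W(\alpha,\psi)\subseteq U_\eta$ for every $\eta$. ∎

For full measure we use a variant of Kurzweil's covering argument, as presented in [2, §2].

**Lemma 3.2.** *Let $F_1,F_2,\dots$ be finite sums of indicator functions of arcs, with $\sigma_j=\int F_j>0$. Let $\mu_j$ be the probability measure with density $F_j/\sigma_j$, and let $K_j$ be the total number of arcs in $F_1,\dots,F_j$. Suppose there are positive numbers $C,X_1,X_2,\dots$ such that:*

1. *$\sum\sigma_j=\infty$ and $\int F_j^2\le C\sigma_j$;*
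2. *$\mu_j(I)\to\operatorname{Leb}(I)$ for every arc $I$;*
3. *$\mu_j(E)\le C(\operatorname{Leb}(E)+K/X_j)^{1/2}$ whenever $E$ is a union of $K$ arcs;*
4. *$\sup_jK_j/X_{j+k}\to0$ as $k\to\infty$.*

*Then for almost every $y$, we have $F_j(y)>0$ for infinitely many $j$.*

**Proof.** Otherwise, for some $j_0$ and $c>0$, the set $\bigcup_{j\ge j_0}\{F_j>0\}$ has measure $1-3c$. Choose $\varepsilon>0$ with $C(3\varepsilon)^{1/2}\le c$, and then $k$ with $K_j\le\varepsilon X_{j+k}$ for all $j$. Restrict all indices to an arithmetic progression in $[j_0,\infty)$, of difference $k$, along which $\sum\sigma_j$ diverges.

Put $U_j=\bigcup_{i<j}\{F_i>0\}$, and choose $j_1$ so that $\operatorname{Leb}(U_j\setminus U_{j_1})\le\varepsilon$ for all $j$. For $j>j_1$ this set is a union of at most $2K_{j-k}$ arcs, so $\mu_j(U_j\setminus U_{j_1})\le c$. For large $j$ we also have $\mu_j(U_{j_1})\le1-2c$. Thus $\mu_j(\mathbb T\setminus U_j)\ge c$, and Cauchy–Schwarz gives
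$$\operatorname{Leb}(\{F_j>0\}\setminus U_j)\ge c^2\sigma_j/C.$$
These sets are disjoint, which contradicts $\sum\sigma_j=\infty$. ∎

**Corollary 3.3.** *Let $(x_n)$ be equidistributed in $\mathbb T$, and let $\mathcal N$ be a set of powers of two. Suppose that*
$$\#\{N/2<m<n\le N:\|x_n-x_m\|\le1/N\}\ll N\qquad(N\in\mathcal N).\tag{3}$$
*If $\sum_{N\in\mathcal N}N\psi(N)=\infty$, then $\limsup B(x_n,\psi(n))$ has full measure.*

**Proof.** If $N$ is the $j$th element of $\mathcal N$, take $X_j=N$, and form $F_j$ from the arcs $B(x_n,\rho)$ with $N/2<n\le N$ and $\rho=\min\{\psi(N),1/(2N)\}$. Conditions 1, 2 and 4 are immediate.

For condition 3, cut $\mathbb T$ into $N$ equal cells, containing $\nu_1,\dots,\nu_N$ of the centers. By (3), $\sum\nu_i^2\ll N$. The $\rho$-neighborhood of $E$ meets at most $N\operatorname{Leb}(E)+3K$ cells, so the condition follows from Cauchy–Schwarz. ∎

We next count close pairs. The argument is modeled on Heath-Brown's proof of [7, Theorem 2], but we need a statement that holds for every $\alpha$. For real $\xi$ and $X,\Delta>0$, we have
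$$\#\{(x,y)\in\mathbb Z^2:1\le x\le X,\ \gcd(x,y)=1,\ |x\xi-y|\le\Delta\}\le1+4X\Delta.\tag{4}$$
Indeed, order these vectors by slope. Consecutive ones span non-overlapping triangles of area at least $1/2$ inside a parallelogram of area $2X\Delta$.

We also use the upper bound sieve [5, Theorem 2.2]. For any set $\mathcal P$ of primes,
$$\#\{n\le X:p\nmid n\text{ for all }p\in\mathcal P\}\ll X\prod_{p\in\mathcal P,\ p\le X}(1-1/p).\tag{5}$$

**Lemma 3.4.** *Let $e,f\in\mathbb N$ with $g=ef\le N^{3/4}$. The number of integer triples $(u,v,y)$ such that*
$$1\le u\le\frac{2N}e,\qquad1\le v\le\frac{2N}f,\qquad\gcd(uv,y)=1,\qquad|uv\alpha-y|\le\frac2{Ng}$$
*is $O(Ng^{-9/8})$, with an absolute implied constant.*

**Proof.** By symmetry, assume $e\le f$. Put $A=2N/e$, $B=2N/f$ and $\Delta=2/(Ng)$. Then
$$N^{1/4}\le B\le2Ng^{-1/2},\qquad AB\Delta=8N/g^2.$$
By (4), each value of $u$, and each value of $v$, occurs in $O(1)$ triples. In particular, we may assume that $g$ is large.

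Suppose first that $\log g>(\log N)^{1/3}$. Since $\sum_{n\le2N}\tau(n)^{30}\ll N(\log N)^{O(1)}$, only $O(N/g^2)$ triples have $\tau(u)>g^{1/10}$ or $\tau(v)>g^{1/10}$. Among the others, each pair $(uv,y)$ arises at most $g^{1/5}$ times. By (4), they number $O(g^{1/5}(1+N/g^2))$. This suffices because $g^{1/5+9/8}\le g^{4/3}\le N$.

Now suppose that $\log g\le(\log N)^{1/3}$, and put $Z=\exp(g^{2/3})$. We discard two sets of triples.

First, discard those where $v$ has no prime factor in $(g,Z]$. Write such a $v$ as $v_1v_2$, where the prime factors of $v_1$ are at most $g$ and those of $v_2$ exceed $Z$. By (5), the number of $v$ with $v_2>1$ is
$$\ll\sum_{v_1}\frac{B}{v_1\log Z}\ll Bg^{-2/3}\log g.$$
By [17, Theorem III.5.1], the number with $v_2=1$ is $\ll B\exp(-\frac{\log B}{2\log g})\ll B/g$. So we have discarded $O(Ng^{-7/6}\log g)$ triples.

Second, cover $(g,Z]$ by $O(g^{2/3})$ intervals $(P,2P]$ with $P=g,2g,4g,\dots$. Let $\omega_P(u)$ count the primes in $(P,2P]$ that divide $u$. Then
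$$\sum_{u\le A}2^{\omega_P(u)}\le A\prod_{P<p\le2P}(1+1/p)\ll N.$$
Discard the $O(N/g^2)$ triples in which $2^{\omega_P(u)}>g^3$ for some $P$.

In each remaining triple, write $v=pv'$ with $p$ a prime in some $(P,2P]$. Fix $P$ and $v'\le B/P$. By (4) with $\xi=v'\alpha$, there are $O(1+AP\Delta)$ choices of $(up,y)$. Each arises from at most $\omega_P(up)\ll\log g$ triples. The total is
$$\ll\log g\sum_P\frac BP(1+AP\Delta)\ll\Big(\frac Bg+\frac{N}{g^{4/3}}\Big)\log g\ll Ng^{-9/8}.\qquad∎$$

It follows that nearly all close pairs are explained by one convergent.

**Proposition 3.5.** *Let $N$ belong to $q$. With $O(N)$ exceptions, every pair of integers $1\le u,v\le2N$ with $\|uv\alpha\|\le2/N$ satisfies*
$$q\mid uv\qquad\text{and}\qquad uv\delta\le2/N.$$

**Proof.** We may assume that $N$ is large. Let $y$ be the integer nearest to $uv\alpha$. Write $g=\gcd(uv,y)=ef$, with $e\mid u$ and $f\mid v$. If $g\le N^{3/4}$, then $(u/e,v/f,y/g)$ is counted by Lemma 3.4. Such pairs number $\ll N\sum_{e,f}(ef)^{-9/8}\ll N$.

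If $g>N^{3/4}$, put $q'=uv/g$ and $a'=y/g$. Then $q'\le4N^{5/4}$ and $|q'\alpha-a'|\le2N^{-7/4}$. Also $q\le N^{3/2}$, and $|q\alpha-a|\le N^{-3/2}$ by (2). Therefore
$$|aq'-a'q|\le q|q'\alpha-a'|+q'|q\alpha-a|\le6N^{-1/4}<1.$$
So $y/(uv)=a/q$, which gives both conclusions. ∎

If $N$ belongs to $q$, we call $N$ *resonant* when
$$N\ge q^{0.99}\qquad\text{and}\qquad N^2\delta\le q^{-0.99}.\tag{6}$$

**Corollary 3.6.** *The sequence $x_n=n^2\alpha$ satisfies (3) on the set of non-resonant $N$.*

**Proof.** Sorting by $e=\gcd(u,q)$ gives
$$\#\{u\le U,\ v\le V:q\mid uv\}\le\sum_{e\mid q}\frac Ue\cdot\frac{Ve}q=\frac{\tau(q)UV}q.\tag{7}$$
Put $u=n-m$ and $v=n+m\in(N,2N]$. Apart from $O(N)$ pairs, Proposition 3.5 gives $q\mid uv$ and $u\le\min\{N,2/(N^2\delta)\}\le2q^{0.99}$. Now apply (7). ∎

To treat resonant $N$, we must describe the clusters. From now on $q$ is large, $o(1)$ refers to $q\to\infty$, and $\omega=\omega(q)$. Two integers are in the same *class* if their squares agree modulo $q$.

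Let $q^*$ be the least positive integer whose square is divisible by $q$. The *type* of $n$ is $d=\gcd(n,q^*)$, and it depends only on the class of $n$. Put $r=q/\gcd(q,d^2)$. The integers of type $d$ are the $dn'$ with $\gcd(n',r)=1$. Two of them, $dm'$ and $dn'$, are in the same class exactly when $m'^2\equiv n'^2\pmod r$.

Let $\kappa(r)\asymp2^{\omega(r)}$ be the number of square roots of $1$ modulo $r$. The density of type $d$, its number of classes, and the value of $\ell_q$ on it are, respectively,
$$\pi_d=\frac{\varphi(r)}{dr},\qquad L_d=\frac{\varphi(r)}{\kappa(r)},\qquad\ell_d=\frac{L_d}{\pi_d}=\frac{dr}{\kappa(r)}.$$

**Lemma 3.7.** *There is an absolute constant $C$ such that, with $D=\exp(C\sqrt\omega)$,*
$$\sum_{d>D}\pi_d\le\sum_{d>D}\frac1d\le\pi_1,\qquad\sum_{d>D}L_d\le L_1,$$
*the sums being over types. For $d\le D$, we have $\pi_d=q^{-o(1)}$ and $q^{1-o(1)}\le\ell_d\ll Dq2^{-\omega}$.*

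**Proof.** We have $q/d^2\le r\le q/d$ and $\omega(r)\ge\omega-\omega(d)$. Hence $\ell_d\ll2^{\omega(d)}\ell_1$, where $\ell_1\asymp q2^{-\omega}$. Since $D$ and $2^\omega$ are $q^{o(1)}$, the last assertions follow. Next, $L_d\ll2^{\omega(d)}\ell_1/d$, and
$$\sum_{d>D}\frac{2^{\omega(d)}}d\le D^{-1/2}\prod_{p\mid q}\big(1+O(p^{-1/2})\big)\le D^{-1/2}\exp(O(\sqrt\omega)).$$
As $1/\pi_1\le\exp(O(\sqrt\omega))$, the first assertions hold for large $C$. ∎

Call a type *small* if $d\le D$. By inclusion–exclusion, an interval of length $X\ge q^{1/2}$ contains $(1+o(1))\pi_dX$ integers of each small type $d$. The other facts that we need about squares modulo $q$ are collected here and proved in the Appendix.

**Lemma 3.8.** *Let $d,d_1,d_2$ be small types, and let $\gcd(a,q)=1$. Let $\mathfrak S(h)$ be $q$ times the probability that $a(n^2-m^2)\equiv h\pmod q$, when $m,n$ are independent uniform residues of types $d_1,d_2$.*

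*(a) The number of pairs $1\le m<n\le X$ of type $d$, in the same class and with $n-m\le Y$, is $O(\pi_dXY/\ell_d)$.*

*(b) For every $H>0$, we have $\sum_{0<|h|\le H}\mathfrak S(h)\ll H+2^{\omega/2}$.*

*(c) Let $h\ne0$, and let $I,J$ each consist of $Y\le q$ consecutive integers. The number of $(m,n)\in I\times J$ of types $d_1,d_2$ with $a(n^2-m^2)\equiv h\pmod q$ is*
$$\pi_{d_1}\pi_{d_2}\mathfrak S(h)Y^2/q+O(|h|q^{1/2+o(1)}).$$

*(d) If $N\ge q^{0.99}$, the points $an^2/q$ with $n\in(N/2,N]$ of type $d$ have discrepancy $O(q^{-1/4})$.*

For $N$ belonging to $q$, let $\sigma(N,d)$ be the contribution of type $d$ to the $N$th term of $\Sigma$. Thus
$$\sigma(N,d)=\begin{cases}N\pi_d\psi(N)&\text{if }N\le\ell_d,\\ \min\{N\pi_d\psi(N),\,N^2\delta L_d\}&\text{if }N>\ell_d.\end{cases}$$
For small $d$, let $N_d=q^{1-o(1)}$ be the largest power of two not exceeding $\ell_d$. If some $N>\ell_d$ belongs to $q$, then so does $N_d$, and
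$$L_d\psi(N_d)\le2\sigma(N_d,d).\tag{8}$$
If that $N$ is resonant, then so is $N_d$.

**Lemma 3.9.** *If $\Sigma(\alpha,\psi)<\infty$, then $S(\alpha,\psi)<\infty$.*

**Proof.** Fix a large $q$ and a small type $d$, and let $N$ range over the powers of two belonging to $q$. Let $\mathcal A$ be a union of at most $L_d$ classes that has $O(N\pi_d)$ elements in each $[N,2N)$. We claim that
$$\sum_N\ \sum_{n\in\mathcal A\cap[N,2N)}\min\{\psi(n),\gamma_n\}\ll\sum_N\sigma(N,d).$$

For $N\le\ell_d$, use $\psi(n)\le\psi(N)$. Over all $N>\ell_d$ together, the integers that are the least positive members of their classes contribute at most $L_d\psi(N_d)$, and (8) applies.

Any other $n$ has an immediate predecessor $m\ge1$ in its class, and $\gamma_n\le\delta(n^2-m^2)$. Over one class in $[N,2N)$, these bounds telescope to at most $4N^2\delta$. So these $n$ contribute $O(\min\{N\pi_d\psi(N),N^2\delta L_d\})$, proving the claim.

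Apply the claim to the integers of each small type. By Lemma 3.7, it also applies, with $d=1$, to the set of all integers whose type is not small. Summing over $q$ finishes the proof. ∎

The next lemma is the main step toward the converse. Let $\Sigma_q$ be the sum of $\sigma(N,d)$ over small $d$ and resonant $N$ belonging to $q$.

**Lemma 3.10.** *Let $q$ be large, with $\Sigma_q>0$. There is a function $F=\sum_n\mathbf 1_{B(n^2\alpha,\rho_n)}$, where $\rho_n\le\psi(n)$ and each $n$ lies in $(N/2,N]$ for some resonant $N$ belonging to $q$, such that*
$$\sigma\overset{\rm def}{=}\int F\asymp\min\{1,\Sigma_q\},\qquad\int F^2\ll\sigma,\qquad\frac1\sigma\int_IF=\operatorname{Leb}(I)+O(q^{-1/4})$$
*for every arc $I$.*

**Proof.** For resonant $N$ and small $d$, the *block* $(N,d)$ consists of the $n\in(N/2,N]$ of type $d$. Give them the common radius
$$\rho_n=\min\{1,1/\Sigma_q\}\,\psi_N(n),$$
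and let $F$ be the sum over all blocks. Then $\sigma\asymp\min\{1,\Sigma_q\}$. Also $N\pi_d\rho_n\le1$, so $\rho_n\le q^{-0.98}$. By (6), the $n$th arc lies within $2q^{-0.98}$ of $an^2/q$. The last assertion therefore follows from Lemma 3.8(d).

It remains to bound the overlaps. Write $\theta=\alpha-a/q=\pm\delta$. If the arcs indexed by $m<n$ meet, there is an integer $h$ such that
$$a(n^2-m^2)\equiv h\pmod q,\qquad|h/q+\theta(n^2-m^2)|\le\rho_m+\rho_n.\tag{9}$$
Their overlap has measure at most $2\min\{\rho_m,\rho_n\}$.

*Pairs with $h=0$.* Here $m$ and $n$ are in the same class. It suffices to show that only $O(N\pi_d)$ such pairs have $n$ in a given block $(N,d)$. Put $\ell=\ell_d$. If $N\le\ell$, this is Lemma 3.8(a) with $X=Y=N$. So suppose $N>\ell$.

If $m>\ell$, then both radii are at most $N\delta\ell$, and (9) gives $n-m\le4\ell$. Lemma 3.8(a) again gives $O(N\pi_d)$ pairs.

To count pairs with $m\le\ell$, let $\nu_i(c)$ be the number of members of the class $c$ in $((i-1)\ell,i\ell]$. Summing over classes of type $d$, Lemma 3.8(a) gives
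$$\sum_{i\le k}\sum_c\nu_i(c)^2\ll\pi_dk\ell\qquad(k\ge1).$$
With $k=\lceil N/\ell\rceil$, the number of pairs is at most
$$\sum_{i\le k}\sum_c\nu_1(c)\nu_i(c)\le\sum_{i\le k}\sum_c\big(\nu_1(c)^2+\nu_i(c)^2\big)\ll N\pi_d.$$

*Pairs with $h\ne0$.* Let $m$ and $n$ lie in the blocks $(M,d_1)$ and $(N,d_2)$, where $M\le N$. Let $\rho'$ and $\rho''$ be the respective radii, and put
$$\rho=\max\{\rho',\rho''\},\qquad H=q(2\rho+N^2\delta),\qquad Z=\min\Big\{N,\frac\rho{N\delta}\Big\}.$$
Then $|h|\le H\le3q^{0.02}$.

Tile $(M/2,M]\times(N/2,N]$ by squares of side $Y$, where $Y\asymp q^{0.9}$ is a power of two. Fix $h$. If a square contains a solution of (9), then every real point $(s,t)$ of that square satisfies
$$|h/q+\theta(t^2-s^2)|\le2\rho+4NY\delta.$$
For fixed $s$, this confines $t\in(N/2,N]$ to an interval of length $O(Z+Y)$. So these squares have total area $O(M(Z+Y))$.

By Lemma 3.8(c), each square contains $O(\pi_{d_1}\pi_{d_2}(\mathfrak S(h)+1)Y^2/q)$ solutions. Summing over $h$ by Lemma 3.8(b), the number of pairs is
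$$\ll\pi_{d_1}\pi_{d_2}M(Z+Y)\frac{H+2^{\omega/2}}q\ll\pi_{d_1}\pi_{d_2}M\Big(N\rho+1+\frac{Z\,2^{\omega/2}}q\Big).\tag{10}$$
Here we used $ZH\le3qN\rho$ and $Y(H+2^{\omega/2})\ll q$.

Multiply (10) by $\min\{\rho',\rho''\}$ and sum over both blocks. The first term gives $O(\sigma^2)$, since $\rho\min\{\rho',\rho''\}=\rho'\rho''$. For the other two terms, bound the minimum by $\rho''$ and sum first over $(M,d_1)$. As $\sum\pi_{d_1}M\le2N$, the second term gives $O(\sigma)$.

For the third term, let $\ell^*=\max_{d\le D}\ell_d$. If $M>\ell^*$, then $\rho\le N\delta\ell^*$, so $Z\le\ell^*$. If $M\le\ell^*$, we use $Z\le N$. Hence $\sum\pi_{d_1}MZ\le4N\ell^*$. By Lemma 3.7,
$$\ell^*2^{\omega/2}/q\ll D2^{-\omega/2}\ll1,$$
so this term also gives $O(\sigma)$. Altogether, $\int F^2\ll\sigma+\sigma^2\ll\sigma$. ∎

**Proof of Theorem 2.1.** By Lemmas 3.1 and 3.9, it is enough to show that $W(\alpha,\psi)$ is full when $\Sigma(\alpha,\psi)=\infty$.

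The $N$th term of $\Sigma$ is at most $N\psi(N)$. If the non-resonant terms have divergent sum, we are done by Corollaries 3.3 and 3.6 and Weyl's equidistribution theorem. So assume that the resonant terms have divergent sum.

We check that the types $d>D$ can be dropped. Fix a large $q$. By Lemma 3.7, for each resonant $N$, the terms $\sigma(N,d)$ with $d>D$ and either $N\le\ell_1$ or $N>\ell_d$ add up to at most $\sigma(N,1)$. The terms with $d>D$ and $\ell_1<N\le\ell_d$, if there are any, have total over all $N$ at most
$$\sum_{d>D}2L_d\psi(N_1)\le4\sigma(N_1,1),$$
by (8). Consequently $\sum_q\Sigma_q=\infty$.

List the large $q$ with $\Sigma_q>0$ as $Q_1<Q_2<\cdots$. For such $q$, (6) gives $\delta\le q^{-2.97}$, so $Q_{j+1}\ge Q_j^{3/2}$ by (2). Let $F_j$ be the function that Lemma 3.10 attaches to $Q_j$. Different $F_j$ use disjoint sets of indices $n$, and those in $F_j$ are less than $Q_{j+1}$. Thus $K_j\le Q_{j+1}$, and all the conditions of Lemma 3.2 hold with $X_j=Q_j^{1/4}$. Hence $W(\alpha,\psi)$ is full. ∎

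## 4. Proof of Theorem 2.2

By Lemma 3.7, the small types have total density at least $1/2$. Therefore
$$\ell_q(n)\ge q^{1-o(1)}\quad\text{for at least half of the residues }n.\tag{11}$$

**Proof of Theorem 2.2.** Suppose that $\Lambda(a/q)\ge2c>0$ for every convergent. Then at least $cq$ residues satisfy $\ell_q(n)\delta^{1/3}\ge c$. For such a residue, $N>\ell_q(n)$ implies $N^2\delta\ell_q(n)\ge c^3$. Hence
$$\Sigma(\alpha,\psi)\ge c\sum_N\min\{N\psi(N),c^3\}.$$
By Cauchy condensation, this diverges whenever $\sum\psi(n)$ does. So $\alpha\in\mathbf K$ by Theorem 2.1.

Conversely, suppose that $\Lambda(a/q)\to0$ along a sequence of convergents. By (11), we have $\delta\le q^{-3+o(1)}$ along this sequence. Pass to a subsequence, indexed by $j\ge1$, along which $\Lambda(a/q)$ and $(q^2\delta)^{1/3}$ are summable and the numbers $T_j=\delta^{-1/3}$ at least double at each step. Set $T_0=0$, and define
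$$\psi(n)=1/T_j\qquad(T_{j-1}<n\le T_j).$$
Then $\sum\psi(n)=\infty$.

Fix a large $j$, write $T=T_j$, and let $a/q$ be the corresponding convergent. Consider the terms of $\Sigma$ with $T_{j-1}<N\le T$. Those with $N<q^{2/3}$ contribute at most $2q^{2/3}/T=2(q^2\delta)^{1/3}$. The other $N$ belong to $q$, because $T^{3/2}<(2qq^+)^{1/2}\le q^+$. For a residue $n$ with $\ell=\ell_q(n)$, summing over these $N$ gives
$$\sum_NN\psi_N(n)\le\sum_{N\le\min\{\ell,T\}}\frac NT+\sum_{\ell<N\le T}N^2\delta\ell\le4\min\{1,\ell/T\}.$$
Averaging over $n$ gives at most $4\Lambda(a/q)$. Thus $\Sigma(\alpha,\psi)<\infty$, and $\alpha\notin\mathbf K$. ∎

**Remark.** By (11), we recover the consequence of [2, 8] that $\mathbf K$ contains every irrational of exponent less than $3$. If the convergent denominators have boundedly many prime factors, then $\pi_1\gg1$ and $\ell_1\gg q$, so membership in $\mathbf K$ is equivalent to (1).

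In general, (1) is not enough. Choose every partial quotient $a_{k+1}$ in $[q_k,2q_k]$, so that $|\alpha-a/q|\asymp q^{-3}$ for all convergents. Within this range we can make $q_{k+1}=a_{k+1}q_k+q_{k-1}$ divisible by any given integer that is at most $q_k$ and coprime to $q_k$. So we can arrange that $\omega(q_k)\to\infty$. The mean of $\ell_q$ is the number of squares modulo $q$, which is at most $(2/3)^{\omega(q)-1}q$. Hence $\Lambda(a/q)\to0$, and $\alpha\notin\mathbf K$.

## 5. Other quadratic polynomials

Kim [11] proved that $\liminf n\|n\alpha-y\|=0$ for every irrational $\alpha$ and almost every $y$. The Fuchs–Kim Theorem shows that no better rate holds for all $\alpha$. In degree two, one gains exactly a logarithm.

**Theorem 5.1.** *For every irrational $\alpha$ and every real $\beta$,*
$$\liminf_{n\to\infty}\ n\log n\,\|\alpha n^2+\beta n-y\|=0\qquad\text{for almost every }y.$$
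*On the other hand, if $\psi(n)=o(1/(n\log n))$, then $W(\alpha,\psi)$ is null for some irrational $\alpha$.*

**Proof.** The sequence $x_n=\alpha n^2+\beta n$ is equidistributed, by Weyl's theorem. Let $\mathcal N$ be the set of $N$ that belong to some $q$ with $N\le q^{0.9}$. For every convergent denominator $q_k$, this set contains all powers of two in $[q_k^{2/3},q_k^{0.9}]$. Hence $\sum_{N\in\mathcal N}1/\log N=\infty$.

We verify (3). With $u=n-m$ and $v=n+m$, we have $x_n-x_m=u(\alpha v+\beta)$. For each $u$, let $v_0$ be the least $v$ occurring in a pair counted by (3). Any other such $v$ satisfies $\|u(v-v_0)\alpha\|\le2/N$. By Proposition 3.5 and (7), the number of pairs is $\ll N+\tau(q)N^2/q\ll N$. The first assertion follows from Corollary 3.3, applied to $\psi(n)=1/(kn\log2n)$ for each $k\in\mathbb N$.

For the second assertion, comparing $n>q_k$ with $m=n-q_k$ gives $\gamma_n\le2n/q_{k+1}$. Splitting at $q_{k+1}^{1/3}$, we find
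$$\sum_{q_k<n\le q_{k+1}}\min\{\psi(n),\gamma_n\}\ll q_{k+1}^{-1/3}+\sup_{n>q_{k+1}^{1/3}}\psi(n)\,n\log n.$$
This is summable if we choose $\alpha$ so that $q_k$ grows fast enough. Now apply Lemma 3.1. ∎

The next statement is the quadratic analogue of a theorem of Bugeaud [3] and Schmeling–Troubetzkoy [16]. For $\beta=0$ and almost every $\alpha$, it is contained in [6].

**Corollary 5.2.** *For every irrational $\alpha$, real $\beta$, and $s>1$, the set of $y$ such that $\|\alpha n^2+\beta n-y\|<n^{-s}$ infinitely often has Hausdorff dimension $1/s$.*

**Proof.** The natural cover gives the upper bound. The Mass Transference Principle [1] says that if $r_n\to0$, $0<t<1$, and $\limsup B(x_n,r_n^t)$ has full measure, then $\limsup B(x_n,r_n)$ has infinite $t$-dimensional Hausdorff measure. By Theorem 5.1, it applies with $r_n=n^{-s}$ and $t=1/s$. ∎

The series $S$ makes sense for any polynomial sequence. Does it always decide the measure? For cubes, we do not know a substitute for Proposition 3.5.

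## Appendix A. Squares modulo $q$

**Proof of Lemma 3.8(a).** Write $r=2^sr_0$ with $r_0$ odd, and put $u=(n-m)/d$ and $v=(n+m)/d$. Then $r\mid uv$. No prime factor of $r_0$ divides both $u$ and $v$, and if $s\ge1$ they are not both divisible by $4$. Hence there is a coprime factorization $r_0=ef$ such that
$$u=2^ieu',\qquad v=2^jfv',\qquad\gcd(u',f)=\gcd(v',e)=1,$$
where one of $i,j$ is $0$ and the other is $\max\{s-1,0\}$. Here
$$u'\le U=\frac Y{2^ide},\qquad v'\le V=\frac{2X}{2^jdf},\qquad UV\le\frac{4XY}{d^2r}.$$

Put $w=\omega(r_0)+2$. If $U,V\ge w$, then (5) bounds the number of pairs $(u',v')$ by $O(UV\varphi(r)/r)$, since the prime factors of $r_0$ above $w$ change the product by a bounded factor. If $U<1$ or $V<1$, there are no pairs.

In the remaining case, $e$ lies in one of $O(\log w)$ intervals of the form $[T,2T)$. The admissible $e$ in such an interval form an antichain under divisibility. By Sperner's theorem, there are $O(2^w/\sqrt w)$ of them, and each contributes at most $UV$ pairs.

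Since $\varphi(r)/r\gg1/\log w$, the total is
$$\ll\frac{XY}{d^2r}\,2^w\Big(\frac{\varphi(r)}r+\frac{\log w}{\sqrt w}\Big)\ll\frac{XY\varphi(r)\kappa(r)}{d^2r^2}=\frac{\pi_dXY}{\ell_d}.\qquad∎$$

**Proof of Lemma 3.8(b).** By the Chinese Remainder Theorem, $\mathfrak S=\prod_{p^k\|q}\mathfrak S_p$, where $\mathfrak S_p$ is defined in the same way modulo $p^k$ and has mean $1$.

Let $p^j\|d_2$. If $2j<k$, then $n^2$ is $p^{2j}$ times a uniform unit square. Its distribution is invariant under translation by $p^{2j+1}$ for odd $p$, and by $2^{2j+3}$ for $p=2$. If $2j\ge k$, then $p^k\mid d_2^2$. In all cases, $\mathfrak S_p$ has a period that is a power of $p$ dividing $4pd_2^2$.

For $p\nmid2d_1d_2$, we may therefore compute modulo $p$. If $p\nmid h$, the congruence $a(n-m)(n+m)\equiv h$ has $p-1$ solutions, so $\mathfrak S_p(h)\le p/(p-1)$. If $p\mid h$, then $\mathfrak S_p(h)=2p/(p-1)$.

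Let $q_1$ be the product of the primes $p\mid q$ with $p>\omega/10$ and $p\nmid2d_1d_2$. Note that $\sum_{p\mid q_1}1/p\le10$. Let $\mathfrak S'$ be the product of the $\mathfrak S_p$ over the other primes. It has mean $1$, and it has a period $R\le8D^44^{\omega/10}$ coprime to $q_1$. We have
$$\mathfrak S(h)\ll\mathfrak S'(h)\sum_{e\mid\gcd(h,q_1)}1.$$
It follows that
$$\sum_{0<|h|\le H}\mathfrak S(h)\ll\sum_{\substack{e\mid q_1\\e\le H}}\Big(\frac He+R\Big)\ll H+RH^{1/2}\prod_{p\mid q}(1+p^{-1/2})\ll H+R^2\exp(O(\sqrt\omega)).$$
The last term is at most $2^{2\omega/5+O(\sqrt\omega)}\ll2^{\omega/2}$. ∎

**Proof of Lemma 3.8(c).** Choose $c$ with $ac\equiv h\pmod q$, so that $\gcd(c,q)\le|h|$. Consider first
$$T(\xi,\eta)=\sum_{\substack{m,n\bmod q\\n^2-m^2\equiv c}}\mathrm e\Big(\frac{\xi m+\eta n}q\Big).$$
Substitute $u=n-m$ and $v=n+m$ modulo $2q$, and detect $u\equiv v\pmod2$ with additive characters. This writes $T$ as the average of four sums of the form
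$$\sum_{\substack{u,v\bmod2q\\uv\equiv c'}}\mathrm e\Big(\frac{Au+Bv}{2q}\Big)=\sum_{f\mid\gcd(B,c',2q)}f\operatorname{Kl}\Big(A,\frac{Bc'}{f^2};\frac{2q}f\Big),$$
where $(A,B,c')\equiv(\eta-\xi,\eta+\xi,c)\pmod q$. The identity comes from sorting by $f=\gcd(u,2q)$, and $\operatorname{Kl}$ denotes the Kloosterman sum. The Weil bound [9, Corollary 11.12],
$$|\operatorname{Kl}(A,B;Q)|\le\tau(Q)\gcd(A,B,Q)^{1/2}Q^{1/2},$$
now gives $T(\xi,\eta)\ll|h|q^{1/2+o(1)}\gcd(\xi,\eta,q)$.

Let $T^*$ be the same sum restricted to the types $d_1,d_2$. By Möbius inversion, the indicator of a type is a signed sum of at most $\tau(q)$ indicators $\mathbf 1_{e\mid m}$ with $e\mid q$. Inserting such an indicator replaces $\xi$ by $\xi+jq/e$ and averages over $j\bmod e$.

For $f\mid q$, put $f_0=\gcd(f,q/e)$. The proportion of $j$ with $f\mid\xi+jq/e$ is $f_0/f$ if $f_0\mid\xi$, and is $0$ otherwise. So the average of $\gcd(\xi+jq/e,q)$ is at most $\tau(q)\gcd(\xi,q)$. The same holds for $\eta$, and therefore
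$$T^*(\xi,\eta)\ll|h|q^{1/2+o(1)}\min\{\gcd(\xi,q),\gcd(\eta,q)\}.$$

Finally, expand the indicators of $I$ and $J$ in additive characters modulo $q$. The coefficient at $\xi$, for $|\xi|\le q/2$, is $O(1/(1+|\xi|))$. The frequency $(0,0)$ gives the main term. The others give the stated error, because $\sum_{1\le\xi\le q}\gcd(\xi,q)/\xi=q^{o(1)}$. ∎

**Proof of Lemma 3.8(d).** The points have the form $bn'^2/r$, where $\gcd(b,r)=1$, $r=q^{1-o(1)}$, and $n'$ runs over the integers in $(N/(2d),N/d]$ coprime to $r$. By completion of Gauss sums, for a reduced fraction $b'/r'$ and an interval $I$,
$$\sum_{j\in I}\mathrm e(b'j^2/r')\ll|I|\,r'^{-1/2}+r'^{1/2}\log2r'.$$

Let $1\le k\le q^{1/4}$. Remove the coprimality condition by Möbius inversion, writing $n'=ej$ with $e\mid r$. The reduced denominator of $kbe^2/r$ is at least $r/(ke^2)$, so
$$\sum_{n'}\mathrm e(kbn'^2/r)\ll2^\omega\big(N(k/r)^{1/2}+r^{1/2}\log2r\big)\ll q^{-1/3}N\pi_d.$$
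The Erdős–Turán inequality [10, Chapter 2, Theorem 2.5] bounds the discrepancy by
$$\ll q^{-1/4}+\sum_{k\le q^{1/4}}\frac{q^{-1/3}}k\ll q^{-1/4}.\qquad∎$$

## References

[1] V. Beresnevich and S. Velani. A mass transference principle and the Duffin–Schaeffer conjecture for Hausdorff measures. *Ann. of Math. (2)*, 164:971–992, 2006.

[2] M. Boshernitzan and J. Chaika. Borel–Cantelli sequences. *J. Anal. Math.*, 117:321–345, 2012.

[3] Y. Bugeaud. A note on inhomogeneous Diophantine approximation. *Glasg. Math. J.*, 45:105–110, 2003.

[4] M. Fuchs and D. H. Kim. On Kurzweil's 0-1 law in inhomogeneous Diophantine approximation. *Acta Arith.*, 173:41–57, 2016.

[5] H. Halberstam and H.-E. Richert. *Sieve Methods*. Academic Press, 1974.

[6] M. Hauke and F. A. Ramírez. Twisted approximation with restricted denominators. arXiv:2508.01433.

[7] D. R. Heath-Brown. Pair correlation for fractional parts of $\alpha n^2$. *Math. Proc. Cambridge Philos. Soc.*, 148:385–407, 2010.

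[8] T. Hille. Pair correlation of quadratic sequences at the mean spacing. arXiv:2612.42214.

[9] H. Iwaniec and E. Kowalski. *Analytic Number Theory*. American Mathematical Society, 2004.

[10] L. Kuipers and H. Niederreiter. *Uniform Distribution of Sequences*. Wiley, 1974.

[11] D. H. Kim. The shrinking target property of irrational rotations. *Nonlinearity*, 20:1637–1643, 2007.

[12] T. Kim and V. Neckrasov. Twisted Diophantine approximation I: Asymptotic theory. arXiv:2609.36411.

[13] S. Kristensen and T. Persson. On the distribution of sequences of the form $(q_ny)$. arXiv:2309.02893.

[14] J. Kurzweil. On the metric theory of inhomogeneous diophantine approximations. *Studia Math.*, 15:84–112, 1955.

[15] Z. Rudnick and P. Sarnak. The pair correlation function of fractional parts of polynomials. *Comm. Math. Phys.*, 194:61–70, 1998.

[16] J. Schmeling and S. Troubetzkoy. Inhomogeneous Diophantine approximation and angular recurrence for polygonal billiards. *Sb. Math.*, 194:295–309, 2003.

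[17] G. Tenenbaum. *Introduction to Analytic and Probabilistic Number Theory*, third edition. American Mathematical Society, 2015.
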